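\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\tnb}{\widetilde\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Incompressible inviscid flows with vacuum]{Local Well-Posedness for\\ Density-Dependent Incompressible\\ Inviscid Flows with Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
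We prove local existence, uniqueness and continuous dependence for smooth solutions of the density-dependent incompressible Euler and ideal MHD equations in every dimension $n\ge2$, when the density has compact support and vanishes like an arbitrary positive power of the distance to the vacuum. The well-posedness condition is that the outer normal derivative of the total pressure, divided by the density, be negative at the vacuum boundary. This is the counterpart of the condition found by Hao and Luo \cite{HL14} for constant density. Two examples show that ill-posedness can occur if the sign is reversed or if the density vanishes to infinite order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns an inviscid incompressible fluid, possibly carrying a frozen-in magnetic field, whose density tends to zero at its edge. The equations are
\begin{subequations}\label{sys}
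\begin{align}
&\rho_t+v\cdot\nb\rho=0,\\
&\rho(v_t+v\cdot\nb v)+\nb P=B\cdot\nb B-\rho\nb\Phi,\label{mom}\\
&B_t+v\cdot\nb B=B\cdot\nb v,\qquad \dv v=\dv B=0,
\end{align}
\end{subequations}
in the region $\mathscr D_t=\{\rho(t,\cdot)>0\}\subset\R^n$, $n\ge2$. Here $\rho$ is the density, $v$ the velocity, $B$ the magnetic field, and $P=p+\frac12|B|^2$ the total pressure. The external potential $\Phi\in C^\infty(\R^n)$ is given. For $B=0$ and $\Phi=0$ these are the density-dependent Euler equations. At the vacuum we require that
\begin{equation}\label{bc}
\D\mathscr D_t\text{ moves with }v,\qquad P=0\ \text{ on }\D\mathscr D_t.
\end{equation}
The initial region $\Omega=\mathscr D_0$ is bounded, connected and smooth, and the initial data are
\begin{equation}\label{data}
\rho_0=w^\alpha,\qquad B_0=w^{\alpha/2}b,\qquad w,v_0,b\in C^\infty(\overline\Omega),\qquad \dv v_0=\dv B_0=0.
\end{equation}
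Here $\alpha>0$ is any real number, $w>0$ in $\Omega$, and $w=0$, $\nb w\ne0$ on $\D\Omega$. Thus $\rho_0$ vanishes to order $\alpha$, and $b$ is the Alfv\'en velocity. We call a solution \emph{smooth} if the flow map $X(t,\cdot)$ of $v$ is a smooth family of embeddings of $\overline\Omega$, and $\rho^{1/\alpha}$ and $\rho^{-1/2}B$ are smooth up to the boundary.

If $\D\Omega$ is connected, one can extend $\rho,B,P$ by zero and $v$ as a smooth divergence-free field. A smooth solution then solves the Cauchy problem for \eqref{sys} in $\R^n$ with compactly supported density, classically if $\alpha>2$. The equations do not determine $v$ in the vacuum.

The divergence of \eqref{mom}, after division by $\rho$, gives
\begin{equation}\label{press}
-\dv(\rho^{-1}\nb P)=H:=\D_iv^j\,\D_jv^i+\Delta\Phi-\dv(\rho^{-1}B\cdot\nb B).
\end{equation}
We shall see that at $t=0$ this equation has exactly one solution of the form $w^{\alpha+1}q_0$ with $q_0\in C^\infty(\overline\Omega)$. Our hypothesis is
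\begin{equation}\label{sign}
a:=-\rho^{-1}\nb_{\mathcal N}P>0\quad\text{on }\D\mathscr D_t,
\end{equation}
where $\mathcal N$ is the outer unit normal and $a$ is the limit from inside. The total pressure is essential here: the same quotient for the fluid pressure $p$ is infinite wherever the Alfv\'en velocity is nonzero.

For constant density and $B=0$, \eqref{sign} is the Taylor sign condition. The free boundary problem is well-posed under it \cite{Wu,CL,L05,CS07} and can be ill-posed without it \cite{Eb}. Hao and Luo \cite{HL14} found that in MHD the condition should be placed on the total pressure, and proved a priori estimates. Well-posedness under their condition was developed in \cite{GW,HL21,LX,IPTT,HY}, always for constant density.

For variable density, local well-posedness goes back to Marsden \cite{Mar} and Beir\~ao da Veiga and Valli \cite{BV}. See \cite{Se} for MHD and \cite{Da,DF} for Besov spaces. These theorems assume $\inf\rho_0>0$. Without that assumption the coefficient in \eqref{press} is unbounded, and so is the factor $\nb\rho/\rho$ in the vorticity equation. With viscosity, vacuum can be handled \cite{Li,DM}. In the inviscid incompressible case we know of no earlier existence theorem for general data whose density decreases to zero.

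We retain the mechanism of \cite{HL14}. Once the total pressure is used, the magnetic force consists of derivatives along a field tangent to the boundary. The sign condition then makes the pressure contribute a positive term to the energy, and the divergence and curl control the remaining derivatives. With vacuum the positive term is a volume integral rather than a boundary integral. For a divergence-free displacement $\xi$, the energy is
\begin{equation}\label{energy}
\int_\Omega w^\alpha\big(G\xi_t\cdot\xi_t+G\D_b\xi\cdot\D_b\xi\big)\,dy+\alpha\int_\Omega w^{\alpha-1}c\,(\xi\cdot\nb w)^2\,dy,
\end{equation}
where $\D_b=b\cdot\nb$, $G$ is the Lagrangian metric, and $c$ has the sign of $a$ on $\D\Omega$. As $\alpha\to0$ the measure $\alpha w^{\alpha-1}dy$ concentrates on $\D\Omega$, and one recovers the type of boundary term used in \cite{CL,HL14}.

Our results are the following.

\begin{theorem}\label{main}
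Let $n\ge2$ and $\alpha>0$, and let the data \eqref{data} satisfy \eqref{sign} at $t=0$. Then there is $T>0$ with these properties.
\begin{enumerate}
\item Problem \eqref{sys}--\eqref{data} has a smooth solution on $[0,T]$, and it satisfies \eqref{sign}.
\item Every smooth solution with the same data agrees with it for as long as both are defined.
\item If divergence-free fields $v_0^j$ tend to $v_0$ in $C^\infty(\overline\Omega)$, then for large $j$ the solutions with data $(\rho_0,v_0^j,B_0)$ exist on $[0,T]$, and their flow maps tend to $X$ in $C^\infty([0,T]\times\overline\Omega)$.
\end{enumerate}
\end{theorem}

No smallness, symmetry or irrotationality is assumed. The hypothesis is often automatic.

\begin{theorem}\label{hopf}
If $H\ge0$ and $H\not\equiv0$ at $t=0$, then \eqref{sign} holds at $t=0$. In particular, for $B_0=0$ and $\Phi=0$ it holds for every nonconstant irrotational $v_0$.
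\end{theorem}

Both the sign and the finite order of vanishing matter.

\begin{theorem}\label{ill}
Let $\Omega$ be the unit disc in $\R^2=\mathbb C$, and let $B_0=0$.

\textup{(i)} Let $\Phi=0$, $w=1-|y|^2$ and $\alpha>0$. The rotation $X_*=e^{it}y$ is a smooth solution with $a=-1$. There are no $k,T,C$ such that every smooth divergence-free $v_0$ sufficiently close to $iy$ in $C^k$ generates a smooth solution on $[0,T]$ with
$\norm{X-X_*}_{C^4([0,T]\times\overline\Omega)}\le C\norm{v_0-iy}_{C^k}$.

\textup{(ii)} Let $\Phi=|y|^2/2$. Let $\rho_0$ be smooth, radial, nonincreasing and positive in $\Omega$, and equal to $\exp(1/\log|y|)$ near $\D\Omega$. The state of rest has $a=1$, and its linearization is
\begin{equation}\label{flat}
\rho_0\xi_{tt}+\nb\Pi=(\xi\cdot\nb\rho_0)\,y,\qquad\dv\xi=0,\qquad\Pi|_{\D\Omega}=0.
\end{equation}
There are no $k,T,C$ such that every divergence-free $\xi_1\in C_c^\infty(\Omega)$ generates a solution $\xi\in C^\infty([0,T]\times\overline\Omega)$ with $\xi(0)=0$, $\xi_t(0)=\xi_1$ and $\sup|\xi_t|\le C\norm{\xi_1}_{C^k}$.
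\end{theorem}

Theorem \ref{main} is a result in $C^\infty$. We do not treat data of finite Sobolev regularity, or the case in which $a\ge0$ vanishes somewhere.

The main difficulty is regularity up to the vacuum. Our estimates spend two tangential derivatives on each normal derivative, which is too much for an iteration in the usual Sobolev scale. We therefore measure smoothness in the variable $r=\sqrt w$. An ordinary differential equation for the pressure in the normal direction, combined with an Alfv\'en wave equation for the curl, shows that in this scale the total loss is independent of the order.

Several tools come from earlier work. Linearizing in Lagrangian coordinates, commuting with Lie derivatives and concluding by the Nash--Moser theorem is Lindblad's scheme \cite{L03,L05}; its linear part was carried over to MHD in \cite{HL21}. Weighted norms like ours are used for compressible gases in a physical vacuum \cite{CS12,JM,IT}, and Makino \cite{Mak} combined such a scale with the Nash--Moser theorem in spherical symmetry. In those problems the pressure is a function of the density, so that its sign and its behavior at the boundary are given by the data. Here both must be found from \eqref{press}.

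Section 2 introduces the Lagrangian system and the norms. Section 3 derives the linearized equations, which are solved in Sections 4 and 5. Section 6 proves Theorem \ref{main}, and Section 7 proves Theorems \ref{hopf} and \ref{ill}. Facts about tame spaces are collected in the appendix.

\section{Reformulation in Lagrangian Coordinates}

From now on $\nb$, $\dv$ and $\curl$ act in the label $y\in\Omega$, and $\nb X$ is the Jacobian matrix. Along the flow,
\[
\rho(t,X)=w^\alpha,\qquad B(t,X)=w^{\alpha/2}\D_bX,\qquad\det\nb X=1.
\]
The condition $\dv B_0=0$ reads $\alpha\,\D_bw=-2w\dv b$. Hence $b$ is tangent to $\D\Omega$, and
\[
(\rho^{-1}B\cdot\nb B)(t,X)=\D_b^2X-(\dv b)\D_bX.
\]

For small $w_0$, identify $\{w\le2w_0\}$ with $\D\Omega\times[0,2w_0]$, with coordinates $(y',w)$. Let $\chi(w)$ be a cutoff equal to $1$ for $w\le w_0$ and supported in $w<2w_0$, and put $N=\chi\D_w$. We call $\{w\le w_0\}$ the collar. Define
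\[
\Box=\D_t^2-\D_b^2,\qquad \tnb q=w^{-\alpha}\nb(w^{\alpha+1}q)=\nb(wq)+\alpha q\nb w.
\]
If $w^{\alpha+1}q\in W_0^{1,1}(\Omega)$, integration from the boundary gives
\begin{equation}\label{avg}
q(y',w)=\int_0^1s^\alpha\,(N\cdot\tnb q)(y',sw)\,ds\quad\text{in the collar}.
\end{equation}

For a smooth solution, $\rho^{-1}\nb P$ is smooth by \eqref{mom}. By \eqref{avg}, $P(t,X)=w^{\alpha+1}q$ with $q$ smooth up to the boundary. The problem becomes
\begin{equation}\label{lag}
\PP(X,q)=0,\qquad X(0)=y,\qquad X_t(0)=v_0,
\end{equation}
where
\[
\PP(X,q)=\Big(\Box X+(\dv b)\D_bX+(\nb\Phi)(X)+(\nb X)^{-T}\tnb q,\ \ \det\nb X-1\Big).
\]
Conversely, a smooth solution of \eqref{lag} gives a smooth solution of \eqref{sys}--\eqref{data} while $X(t,\cdot)$ is an embedding. Condition \eqref{sign} says that $q>0$ on $\D\Omega$. Note that $\PP$ has smooth coefficients for every real $\alpha$.

We next choose vector fields. Let $T_1,T_2,\dots$ be finitely many fields spanning the tangent spaces of $\D\Omega$, extended independently of $w$. Put $Z_0=\D_t$, and let $Z_1,\dots,Z_p$ be the fields
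\[
wN,\qquad\chi T_i,\qquad(1-\chi)\D_{y_i}.
\]
Every smooth field tangent to $\D\Omega$, in particular $b$, is a combination of $Z_1,\dots,Z_p$ with smooth coefficients. Put
\[
r=\sqrt w,\qquad Y=2rN,
\]
so that $Y=\D_r$ in the collar. A \emph{word} is a product of letters $Z_0,\dots,Z_p,Y$. We use the following notation.
\begin{itemize}
\item $\langle u_1,u_2\rangle=\int_\Omega w^\alpha u_1\cdot u_2\,dy$, and $\norm{\cdot}$ is the norm of $L^2_\alpha=L^2(w^\alpha dy)$.
\item $\norm{u}_{k,l}$ is the sum of $\norm{Wu}$ over all words $W$ of length at most $k$ with at most $l$ letters $Y$. The norm $\norm{u}'_{k,l}$ is defined with $N$ in place of $Y$.
\item $|u|_k$ is the maximum of $\sup_{[0,1]\times\Omega}|Wu|$ over all words of length at most $k$.
\item $\E$ is $C^\infty([0,1]\times\overline\Omega)$, graded by the norms $|\cdot|_k$. Its subspace $\E_0$ consists of the \emph{flat} functions, which vanish to infinite order at $t=0$.
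\item $Du=(u,\D_tu,\D_bu)$, and $Z^{\le1}u=(u,Z_0u,\dots,Z_pu)$.
\end{itemize}

In the collar, $[Y,wN]=\frac12Y$ and $[N,wN]=N$, while $Y$ and $N$ commute with the other $Z_i$. Away from $\D\Omega$, both are combinations of the $Z_i$. So is each $[Z_i,Z_j]$, everywhere. Consequently, for a word $W$, the commutator $[W,\D_b]$ is a combination of words that are no longer than $W$ and contain no more letters $Y$. The same holds with $N$.

If $\beta$ is a smooth field tangent to $\D\Omega$, then
\begin{equation}\label{ibp}
\int_\Omega\dv(u\beta)\,dy=0\quad\text{whenever }u,\D_\beta u\in L^1(\Omega).
\end{equation}
Indeed, $\D_\beta[\chi(w/\eps)]$ is bounded uniformly in $\eps$ and tends to zero pointwise.

\begin{lemma}\label{wave}
If $u$ is flat and $\norm{u}_{k+2,l}$ is bounded in time, then
\[
\norm{Du(t)}_{k,l}\le C\int_0^t\norm{\Box u}_{k,l}\,dt'.
\]
The same holds for the primed norms. It also holds if the measure $w^\alpha dy$ is multiplied throughout by $(w/(w+\eps))^{2j}$, with $C$ independent of $\eps>0$.
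\end{lemma}

\begin{proof}
The logarithm of each weight has a bounded derivative along $b$, uniformly in $\eps$. Multiplying $\Box u$ by $u_t$ and using \eqref{ibp} gives
$\frac{d}{dt}\norm{Du}^2\le C\norm{Du}(\norm{Du}+\norm{\Box u})$.
For a word $W$,
\[
[W,\D_b^2]=2\D_b[W,\D_b]+[[W,\D_b],\D_b].
\]
Thus $[W,\Box]u$ is a combination of terms $DW'u$, where $W'$ is no longer than $W$ and has no more letters $Y$ (or $N$). Apply the first inequality to each $Wu$, sum, and use Gronwall's inequality.
\end{proof}

\section{The Linearized Equations and Their Energy}

Let $(X,q)\in\E$ be arbitrary with $J=\det\nb X>0$. For a variation $(\delta X,\delta q)$, set
\begin{equation}\label{good}
\eta=(\nb X)^{-1}\delta X,\qquad\xi=J\eta,\qquad\sigma=\delta q-\eta\cdot\nb q.
\end{equation}
The last quantity is a good unknown in the sense of Alinhac \cite{Al}. We write $\xi_w=\xi\cdot\nb w$.

\begin{lemma}\label{lin}
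After its first component is multiplied by $(\nb X)^T$, the derivative $\PP'(X,q)(\delta X,\delta q)$ is the left side of
\begin{equation}\label{L}
G\Box\xi+E\,D\xi-\nb(c\,\xi_w)+\tnb\sigma=f,\qquad\dv\xi=g.
\end{equation}
Here $G=J^{-1}(\nb X)^T\nb X$ and $c=(\alpha+1)q/J$. The matrix $E$ is a smooth function of $y$, $X$, $q$ and finitely many derivatives of $X$ and $q$.
\end{lemma}

\begin{proof}
Piola's identity gives $\delta J=\dv\xi$. Let $F=(\nb X)^{-T}\tnb q$. Varying $(\nb X)^TF=\tnb q$ and using $\delta X\cdot F=\eta\cdot\tnb q$, we obtain
\[
(\nb X)^T\delta F=\tnb\delta q-\nb(\eta\cdot\tnb q)+(\nb F)^T\delta X.
\]
Now $\eta\cdot\tnb q=w\,\eta\cdot\nb q+c\,\xi_w$ and
$\tnb(\eta\cdot\nb q)=\nb(w\,\eta\cdot\nb q)+\alpha(\eta\cdot\nb q)\nb w$. Hence
\begin{equation}\label{dF}
(\nb X)^T\delta F=\tnb\sigma-\nb(c\,\xi_w)+\alpha(\eta\cdot\nb q)\nb w+(\nb F)^T\delta X.
\end{equation}
The last two terms contain no derivative of $\xi$. The remaining terms of $\PP$ contribute $G\Box\xi$ and a matrix times $D\xi$.
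\end{proof}

If $\zeta$ is smooth and divergence-free, then $\langle\tnb\sigma,\zeta\rangle=0$, and integration by parts gives
\begin{equation}\label{sym}
-\langle\nb(c\,\xi_w),\zeta\rangle=\alpha\int_\Omega w^{\alpha-1}c\,\xi_w\zeta_w\,dy.
\end{equation}
Taking $\zeta=\xi_t$ produces the energy \eqref{energy}. The next two sections prove the following theorem.

\begin{theorem}\label{linear}
Fix a smooth field $b$ tangent to $\D\Omega$, and let $\delta>0$. Suppose that $\ba=(G,E,c)\in\E$, that $G$ is symmetric with $G\ge\delta$, and that either $c\ge\delta$ on $[0,1]\times\D\Omega$ or $c\equiv0$.

Then for all $f,g\in\E_0$, system \eqref{L} has a unique solution $(\xi,\sigma)\in\E_0$. If $f$ and $g$ vanish for $t\le\tau$, so does the solution. There is $d=d(n,\alpha)$ such that, whenever $|\ba|_d\le1/\delta$,
\begin{equation}\label{tame}
|(\xi,\sigma)|_k\le C_{k,\delta}\big(|(f,g)|_{k+d}+|\ba|_{k+d}\,|(f,g)|_d\big)\qquad(k\ge0).
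\end{equation}
\end{theorem}

By Lemma \ref{app}(iv) we may subtract a field with divergence $g$, which changes $f$ by a term obeying a tame bound. So we assume $g=0$. Put
\[
A_j=1+|\ba|_{j+8},\qquad\Gamma_k=|f|_{k+8}+A_k|f|_8.
\]
Constants may depend on $\delta$, $A_0$ and the order of differentiation. The letter $S$ denotes any matrix that is a smooth function of $y$ and of the derivatives of $\ba$ of order at most three. By Lemma \ref{app} and the Leibniz rule,
\begin{equation}\label{calc}
|S|_j\le CA_j,\qquad A_i\Gamma_j\le C\Gamma_{i+j},\qquad
\norm{Su}_{k,l}\le C\sum_{j\le k}A_{k-j}\norm{u}_{j,l}.
\end{equation}

\section{The Tangential Energy Estimates}

Put $\theta=0$ if $c\equiv0$, and $\theta=1$ otherwise. Let $\V$ be the Hilbert space of divergence-free fields $\zeta$ with
\[
\zeta,\ Z_1\zeta,\dots,Z_p\zeta,\ \theta w^{-1/2}\zeta_w\in L^2_\alpha.
\]
Since $\alpha>0$, it contains all divergence-free fields in $C^\infty(\overline\Omega)$. We use the Lie derivatives
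\[
\LL_Z\zeta=Z\zeta-(\nb Z)\zeta+(\dv Z)\zeta,\qquad\LL_Z^*h=Zh+(\nb Z)^Th,
\]
both of which mean $\D_t$ when $Z=Z_0$. The first preserves the condition $\dv\zeta=0$. For spatial $Z$,
\begin{equation}\label{dual}
\LL_Z^*h\cdot\zeta+h\cdot\LL_Z\zeta=\dv((h\cdot\zeta)Z).
\end{equation}
For $I=(i_1,\dots,i_k)$ we write $\xi^I=\LL_{Z_{i_1}}\cdots\LL_{Z_{i_k}}\xi$ and $|I|=k$.

We regularize by treating $\eps Z_1,\dots,\eps Z_p$, for $0<\eps\le1$, as additional magnetic fields. Put
\begin{gather*}
\Box_\eps=\Box-\eps^2\sum_{i\ge1}Z_i^2,\qquad D_\eps\xi=(D\xi,\eps Z_1\xi,\dots,\eps Z_p\xi),\\
h_\eps=w^\alpha(G\Box_\eps\xi+E\,D\xi-f)+\alpha w^{\alpha-1}c\,\xi_w\nb w.
\end{gather*}
In view of \eqref{sym}, we solve
\begin{equation}\label{weak}
\int_\Omega h_\eps\cdot\zeta\,dy=0\quad\text{for all }\zeta\in\V.
\end{equation}
Each term $-\langle G\D_\beta^2\xi,\zeta\rangle$, with $\beta=b$ or $\eps Z_i$, is understood after one integration by parts. It then has the form $\langle G\D_\beta\xi,\D_\beta\zeta\rangle+\langle S\D_\beta\xi,\zeta\rangle$.

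\begin{lemma}\label{galerkin}
For $\eps>0$, problem \eqref{weak} has a flat solution with $\xi^I\in C^\infty([0,1];\V)$ for every $I$.
\end{lemma}

\begin{proof}
The problem has the form
\[
\mathfrak m(\xi_{tt},\zeta)+\mathfrak a(\xi,\zeta)+\mathfrak b_1(\xi_t,\zeta)+\mathfrak b_0(\xi,\zeta)=\langle f,\zeta\rangle.
\]
The form $\mathfrak m$ is bounded, symmetric and coercive on $L^2_\alpha$. The form $\mathfrak a$ is bounded and symmetric on $\V$, and it is coercive after adding a multiple of $\norm{\cdot}^2$. The forms $\mathfrak b_1$ and $\mathfrak b_0$ are bounded on $L^2_\alpha\times L^2_\alpha$ and $\V\times L^2_\alpha$, respectively.

Allow the forms and $f$ to depend smoothly on a further parameter $s\in\R^k$. The Galerkin approximations in a fixed basis of $\V$, with zero initial data, are flat and smooth in $(t,s)$. Apply $\D_t^i\D_s^\gamma$ and test with $\D_t^{i+1}\D_s^\gamma\xi$. Integrate by parts in $t$ in each term where a derivative falls on $\mathfrak a$. By Gronwall's inequality and induction, first on $|\gamma|$ and then on $i$, all derivatives are bounded in $\V$ uniformly in the approximation. We obtain a flat solution that is smooth in $(t,s)$ with values in $\V$. It is unique by the energy estimate.

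For the spatial derivatives we use the parameter trick of Angenent \cite{An}. Let $\varphi_s$ be the composition of the flows of $k$ spatial fields $Z_i$ for small times $s_1,\dots,s_k$, and let
\[
U_s\zeta=\det(\nb\varphi_s)\,(\nb\varphi_s)^{-1}\,\zeta\circ\varphi_s.
\]
The map $\varphi_s$ preserves tangency to $\D\Omega$, and $(w\circ\varphi_s)/w$ is smooth and positive. Hence $U_s$ is an automorphism of $\V$. The field $U_s\xi$ solves the problem with the forms $\mathfrak m(U_s^{-1}\cdot,U_s^{-1}\cdot)$, and so on. After changing variables in the integrals, only the coefficients depend on $s$, and they do so smoothly. Thus $U_s\xi$ is smooth in $(t,s)$ with values in $\V$. Apply $\D_{s_1}\cdots\D_{s_k}$ at $s=0$.
\end{proof}

\begin{lemma}\label{tangential}
There is a flat solution $(\xi,\sigma)$ of \eqref{L}, smooth in $[0,1]\times\Omega$, with $w^{\alpha+1}\sigma\in C^\infty([0,1];W_0^{1,1}(\Omega))$ and
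\begin{equation}\label{tan}
\sup_t\norm{D\xi}_{k,0}\le C\Gamma_k\qquad(k\ge0).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: commutation.} Let $\xi$ be given by Lemma \ref{galerkin}. By \eqref{ibp} and \eqref{dual}, every iterated $\LL^*$-derivative of $h_\eps$ annihilates each $\zeta$ all of whose Lie derivatives lie in $\V$. Since $Zw/w$ is smooth, Lie differentiation preserves the class of tensors
\[
w^{\alpha-1}c'\,\nb w\otimes\nb w+w^\alpha C',\qquad c',C'\text{ smooth}.
\]
Moreover, $\Box_\eps\xi$ and $[\LL_Z,\Box_\eps]\xi$ are combinations of the $D_\eps\xi^K$ with $|K|\le1$, with coefficients that are smooth uniformly in $\eps$. The Leibniz rule therefore gives, for $|I|\le k$,
\begin{multline}\label{comm}
\langle G\Box_\eps\xi^I,\zeta\rangle+\alpha\Big\langle w^{-1}\Big(c\,\xi^I_w+\sum_{|K|<|I|}c_{IK}\xi^K_w\Big),\zeta_w\Big\rangle\\
=\Big\langle f_I+\sum_{|K|\le|I|}C_{IK}D_\eps\xi^K,\zeta\Big\rangle.
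\end{multline}
Here $\norm{f_I}\le C|f|_k$. The coefficient $c_{IK}$ contains at most $|I|-|K|$ derivatives $Z$ of $c$, and $C_{IK}$ contains at most $|I|-|K|+1$ such derivatives of $\ba$. In particular,
\[
|c_{IK}|+|\D_tc_{IK}|\le CA_{k-|K|-1},\qquad|C_{IK}|\le CA_{k-|K|}.
\]

\emph{Step 2: the estimate.} Put
\[
E_k(t)^2=\sum_{|I|\le k}\big(\norm{D_\eps\xi^I}^2+\theta\norm{w^{-1/2}\xi_w^I}^2\big).
\]
Take $\zeta=\D_t\xi^I$ in \eqref{comm}. The leading terms give half the time derivative of \eqref{energy} for $\xi^I$, including the additional fields, with an error $O(E_k^2)$. For the terms with $c_{IK}$ we write
\[
\langle w^{-1}c_{IK}\xi_w^K,\D_t\xi_w^I\rangle
=\frac d{dt}\langle w^{-1}c_{IK}\xi_w^K,\xi_w^I\rangle-\langle w^{-1}\D_t(c_{IK}\xi_w^K),\xi_w^I\rangle.
\]
The first pairing on the right is at most $CA_{k-|K|-1}E_{|K|}E_k$. The second is at most $CA_{k-|K|-1}E_{|K|+1}E_k$, because $\D_t$ is one of the fields $Z_i$.

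If $\theta=1$, then $c\ge\delta/2$ near $\D\Omega$. On the rest of $\Omega$, the last integral in \eqref{energy} is bounded by $C\norm{\xi^I}^2\le C\int_0^tE_k^2$. Integrating in time and using Young's inequality, we get
\[
E_k(t)^2\le C\int_0^tE_k^2\,dt'+C\Big(|f|_k+\sum_{j<k}A_{k-j}\sup_tE_j\Big)^2.
\]
Gronwall's inequality, induction and \eqref{calc} give $E_k\le C\Gamma_k$, uniformly in $\eps$. A weak limit as $\eps\to0$ satisfies these bounds for all $k$ and solves \eqref{weak} with $\eps=0$. This proves \eqref{tan} and interior smoothness.

\emph{Step 3: the pressure.} In the collar, $\D_{y_i}-(\D_{y_i}w)N$ is tangential. So $\dv\xi=0$ expresses $\nb w\cdot N\xi$ through the $Z_i\xi$, and $\nb(c\,\xi_w)=SZ^{\le1}\xi$. Therefore
\begin{equation}\label{Q}
Q:=f-G\Box\xi-E\,D\xi+\nb(c\,\xi_w)=f+SZ^{\le1}D\xi
\end{equation}
belongs to $L^2_\alpha$. We have $w^{\alpha-1}c\,\xi_w\in L^1$, and so $w^\alpha c\,\xi_w\in W_0^{1,1}$. Since $w^\alpha Q=\nb(w^\alpha c\,\xi_w)-h_0$, the field $w^\alpha Q\in L^1$ annihilates all divergence-free $\zeta\in C^\infty(\overline\Omega)$.

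Taking $\zeta$ with compact support shows that $w^\alpha Q=\nb\Pi$ for some $\Pi\in W^{1,1}(\Omega)$. For general $\zeta$, the normal trace is an arbitrary smooth function of mean zero on $\D\Omega$. Hence the trace of $\Pi$ is constant, and we may take it to be zero. Then $\sigma=w^{-\alpha-1}\Pi$ satisfies $\tnb\sigma=Q$, which is \eqref{L}. The same argument applies to all time derivatives.
\end{proof}

\section{The General $k$-th Order Energy Estimates}

Let $(\xi,\sigma)$ be the solution just constructed. The second estimate below gains one derivative on the pressure, at the price of a factor $r$.

\begin{lemma}\label{sigma}
We have
\begin{gather}
\norm{\sigma}_{k,l}\le C\norm{Q}_{k,l},\qquad\norm{\sigma}'_{k,l}\le C\norm{Q}'_{k,l},\label{s1}\\
\norm{r\sigma}_{k,l}\le C\big(\norm{Q}_{k,0}+\norm{Q}_{k-1,l}\big).\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
In the collar we use \eqref{avg}. The dilation $u\mapsto u(y',sw)$ has norm at most $Cs^{-(\alpha+1)/2}$ on $L^2_\alpha$. It commutes with the $Z_i$, while $Y$ and $N$ produce the factors $s^{1/2}$ and $s$. Since $\int_0^1s^{(\alpha-1)/2}ds<\infty$, Minkowski's inequality gives \eqref{s1} there.

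In the collar we also have
\[
Y(r\sigma)=\sigma+2w\D_w\sigma=2N\cdot Q-(2\alpha+1)\sigma.
\]
A word containing $Y$ is a combination of words in which $Y$ acts first, so its action on $r\sigma$ is bounded by $\norm{Q}_{k-1,l}$. Words without $Y$ are bounded by $\norm{\sigma}_{k,0}$. This gives \eqref{s2} in the collar.

On $\{w\ge w_0/2\}$, all these norms are bounded by $C\norm{Q}_{k,0}$. This follows from $\nb(w^{\alpha+1}\sigma)=w^\alpha Q$, Poincar\'e's inequality, and the estimate on the overlap with the collar.
\end{proof}

Put $\omega=\curl(G\xi)$, where $(\curl u)_{ij}=\D_iu_j-\D_ju_i$. The first identity below is a version of the div--curl lemma of \cite[Lemma 5.5]{CL}.

\begin{lemma}
We have
\begin{gather}
\nb\xi=S\omega+SZ^{\le1}\xi,\label{dc}\\
\Box\omega=\alpha\,\nb w\wedge\nb\sigma+S\,D\omega+SZ^{\le1}D\xi+\curl f.\label{om}
\end{gather}
\end{lemma}

\begin{proof}
In the collar, up to terms $SZ^{\le1}\xi$,
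\[
0=\dv\xi=\nb w\cdot N\xi,\qquad\omega=\nb w\wedge G\,N\xi.
\]
The map $V\mapsto(\nb w\cdot V,\nb w\wedge GV)$ is injective: if both entries vanish, then $GV\cdot V=0$. It therefore has a left inverse depending smoothly on $G$ and $y$. This proves \eqref{dc} in the collar. Away from the boundary \eqref{dc} is trivial.

Write \eqref{L} as $\Box(G\xi)+S\,D\xi-\nb(c\,\xi_w)+\tnb\sigma=f$ and take the curl. We have $\curl\tnb\sigma=-\alpha\,\nb w\wedge\nb\sigma$. Also, $[\nb,\D_b^2]$ is a combination of $\D_b\nb$ and $\nb$. Thus
\[
\Box\omega=\alpha\,\nb w\wedge\nb\sigma+S\,D\nb\xi+S\,D\xi+\curl f.
\]
Substituting \eqref{dc} gives \eqref{om}.
\end{proof}

The components of $\nb w\wedge\nb$ are fields tangent to the level sets of $w$. Hence they are combinations of the $Z_i$, and they commute with multiplication by $r$.

\begin{lemma}\label{smooth}
The solution $(\xi,\sigma)$ belongs to $\E_0$.
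\end{lemma}

\begin{proof}
We show by induction on $l$ that $\norm{\xi}'_{k,l}$ is bounded in time for every $k$. The case $l=0$ is \eqref{tan}. Assume the claim for $l-1$. By \eqref{Q} and \eqref{s1}, every term on the right of \eqref{om} except $S\,D\omega$ is bounded in all the norms $\norm{\cdot}'_{k,l-1}$.

An operator containing at most $l$ transversal derivatives becomes a combination of products of the $Z_i$ after multiplication by $w^l$. So all the norms $\norm{\omega}'_{k,l-1}$ are finite once the weight $(w/(w+\eps))^{2l}$ is inserted. Lemma \ref{wave} and Gronwall's inequality bound them uniformly in $\eps$. Let $\eps\to0$ and use \eqref{dc}. This proves the claim for $l$.

Thus all derivatives of $\xi$ are bounded in $L^2_\alpha$, and by \eqref{s1} so are those of $\sigma$. Hardy's and Sobolev's inequalities give smoothness up to the boundary.
\end{proof}

\begin{lemma}\label{high}
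Put $e_{k,l}=\sup_t\norm{D\xi}_{k,l}$. Then $e_{k,l}\le C\Gamma_{k+1}$ for all $k$ and $l$.
\end{lemma}

\begin{proof}
For $l=0$, and hence for $k=0$, use \eqref{tan}. Let $k,l\ge1$. Assume the result for all smaller $k$ and for the pair $(k,l-1)$. By \eqref{Q}, \eqref{calc}, \eqref{tan} and the induction hypothesis,
\begin{align*}
\norm{Q}_{k,0}&\le C|f|_k+C\sum_{j\le k}A_{k-j}e_{j+1,0}\le C\Gamma_{k+1},\\
\norm{Q}_{k-1,l-1}+\norm{SZ^{\le1}D\xi}_{k-1,l-1}&\le C|f|_k+C\sum_{j\le k-1}A_{k-1-j}e_{j+1,l-1}\le C\Gamma_{k+1}.
\end{align*}
Therefore \eqref{s2} gives $\norm{r\sigma}_{k,l-1}\le C\Gamma_{k+1}$.

Let $\lambda=r\omega$. Since $\D_br/r$ is smooth, \eqref{om} gives
\[
\Box\lambda=\alpha\,\nb w\wedge\nb(r\sigma)+S\,D\lambda+rSZ^{\le1}D\xi+r\curl f.
\]
We have just bounded the first and third terms by $C\Gamma_{k+1}$ in $\norm{\cdot}_{k-1,l-1}$, and the last term obeys the same bound.

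For the second term, note that $r\nb$ is a combination of $Y$ and the $Z_i$. The induction hypothesis thus gives $\norm{D\lambda}_{j,j}\le C\Gamma_{j+2}$ for $j\le k-2$. By \eqref{calc},
\[
\norm{\Box\lambda}_{k-1,l-1}\le C\norm{D\lambda}_{k-1,l-1}+C\Gamma_{k+1}.
\]
Lemma \ref{wave} and Gronwall's inequality yield $\norm{D\lambda}_{k-1,l-1}\le C\Gamma_{k+1}$.

Finally, \eqref{dc} gives $Y\xi=S\lambda+rSZ^{\le1}\xi$. Moving one letter $Y$ next to $\xi$ in each word that contains one, we conclude that
\[
e_{k,l}\le C\Big(\sup_t\norm{DY\xi}_{k-1,l-1}+e_{k,l-1}+e_{k-1,l}\Big)\le C\Gamma_{k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Existence follows from Lemmas \ref{tangential} and \ref{smooth}. Lemma \ref{high}, \eqref{Q}, \eqref{s1} and Lemma \ref{app}(iii) give \eqref{tame}.

Suppose $f=g=0$ for $t\le\tau$. By \eqref{sym}, the estimate of $E_0$ in Lemma \ref{tangential} applies on $[0,\tau]$ to any solution in $\E_0$. It gives $\xi=0$ there. Then $\tnb\sigma=0$, so $\sigma=0$. This also proves uniqueness.
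\end{proof}

\begin{corollary}\label{ell}
The operator $\dv\tnb$ is an isomorphism of $C^\infty(\overline\Omega)$.
\end{corollary}

\begin{proof}
If $\dv\tnb q=0$, then $\norm{\tnb q}^2=-\int w^{\alpha+1}q\,\dv\tnb q\,dy=0$, so $q=0$.

Given $h\in C^\infty(\overline\Omega)$, choose a flat function $\vartheta(t)$ with $\vartheta''(1)=-1$. Apply Theorem \ref{linear} with $b=0$, $G=I$, $E=0$, $c=0$, $f=0$ and $g=\vartheta h$. Then $\dv\tnb\sigma=-\vartheta''h$, which equals $h$ at $t=1$. The inverse is continuous by \eqref{tame}.
\end{proof}

In particular, the initial pressure and condition \eqref{sign} at $t=0$ are well defined.

\section{Construction and Uniqueness of Solutions}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the Taylor series.} Insert
\[
X=y+tv_0+\sum_{j\ge2}t^jX_j,\qquad q=\sum_{j\ge0}t^jq_j
\]
in \eqref{lag}. The second component of $\PP$ vanishes at orders $t^0$ and $t^1$. For $j\ge0$, the first component at order $t^j$ and the second at order $t^{j+2}$ prescribe
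\[
(j+1)(j+2)X_{j+2}+\tnb q_j\qquad\text{and}\qquad\dv X_{j+2}
\]
in terms of earlier coefficients. By Corollary \ref{ell}, all coefficients are uniquely determined in $C^\infty(\overline\Omega)$ and depend continuously on $v_0$. The coefficient $q_0$ is the one given by \eqref{press}.

Borel's lemma gives $\bar U=(\bar X,\bar q)\in\E$ with this series. Thus $\PP(\bar U)\in\E_0$. If the time cutoffs in that lemma are short enough, then $\det\nb\bar X>0$ on $[0,1]\times\overline\Omega$ and $\bar q>0$ on $[0,1]\times\D\Omega$.

\emph{Step 2: existence.} Near $(\bar U,0)$ in $\E\times\E_0$, consider the smooth tame map
\[
\Psi(U,V)=\big(U,\ \PP(U+V)-\PP(U)\big)\in\E\times\E_0.
\]
Its derivative is triangular, with diagonal entries the identity and $\PP'(U+V)|_{\E_0}$. By Lemma \ref{lin} and Theorem \ref{linear}, the latter is invertible and its inverse satisfies tame estimates. These estimates and the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$ show that the family of inverses is continuous. By Theorem \ref{NM}, $\Psi$ has a smooth local inverse on a convex neighborhood of $(\bar U,0)$.

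Let $\psi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. Since $\PP(\bar U)$ is flat, $\psi(t/T)\PP(\bar U)\to0$ in $\E_0$ as $T\to0$. For small $T$ we can therefore solve
\begin{equation}\label{solve}
\Psi(\bar U,V)=\big(\bar U,-\psi(t/T)\PP(\bar U)\big).
\end{equation}
Then $(X,q)=\bar U+V$ solves \eqref{lag} on $[0,T]$, with $q>0$ on the boundary. After restricting to a shorter interval, $X(t,\cdot)$ is an embedding. This proves (1).

\emph{Step 3: dependence on the velocity.} If $v_0^j\to v_0$, each Taylor coefficient ranges over a bounded subset of $C^\infty(\overline\Omega)$. We can then choose the cutoffs in Borel's lemma independently of $j$. Applying the lemma to the difference of the two series gives approximate solutions $\bar U^j\to\bar U$ in $\E$. Replace $\bar U$ by $\bar U^j$ in \eqref{solve}. Continuity of $\Psi^{-1}$ proves (3).

\emph{Step 4: uniqueness.} Let $U_1$ and $U_2$ be smooth solutions of \eqref{lag}. By Step 1, each $U_i-\bar U$ is flat. So $V_i=\psi(t/\tau)(U_i-\bar U)$ tends to zero in $\E_0$ as $\tau\to0$. Fix a small $\tau$ and write $\Psi(\bar U,V_i)=(\bar U,f_i)$. Then $f_1=f_2$ for $t\le\tau$.

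Let $(\bar U,V(s))=\Psi^{-1}(\bar U,f_1+s(f_2-f_1))$ for $0\le s\le1$. Differentiation gives
\[
\PP'(\bar U+V(s))\,V'(s)=f_2-f_1.
\]
By Theorem \ref{linear}, $V'(s)=0$ for $t\le\tau$. Hence $U_1=U_2$ on $[0,\tau]$.

Now let $U_1$ be the solution from Step 2. At each later time, its Eulerian state again has the form \eqref{data} and satisfies \eqref{sign}. The argument can therefore be restarted at the last time up to which the two solutions agree. This proves (2).
\end{proof}

\section{Justification of the Assumptions}

\begin{proof}[Proof of Theorem \ref{hopf}]
The function $P=w^{\alpha+1}q_0$ is continuous on $\overline\Omega$, vanishes on $\D\Omega$, and satisfies $-\dv(w^{-\alpha}\nb P)=H$. By the strong maximum principle, $P>0$ in $\Omega$. On $\D\Omega$,
\[
\dv\tnb(1+Kw)=(\alpha+2)K|\nb w|^2+(\alpha+1)\Delta w,
\]
which is positive for large $K$. So $w^{\alpha+1}(1+Kw)$ is a subsolution in some strip $\{w<w_1\}$. For small $\eps>0$ we have $P\ge\eps w^{\alpha+1}(1+Kw)$ on the boundary of this strip, and hence inside it. Therefore $q_0\ge\eps$ on $\D\Omega$.

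In the irrotational case, $H=|\nb v_0|^2$.
\end{proof}

The first example uses Ebin's growing modes \cite{Eb}, which persist for our densities.

\begin{proof}[Proof of Theorem \ref{ill}(i)]
The rotation solves \eqref{lag} with $q_*=-1/(2\alpha+2)$, so $a=-1$. Suppose that $k,T,C$ exist, and take $v_0=iy+\eps\bar y^{\,m}$. Since $\tnb q=-(\nb X)^TX_{tt}$, formula \eqref{avg} gives $q-q_*=O(\eps)$ in $C^2$.

By the Arzel\`a--Ascoli theorem, a subsequence of $\eps^{-1}(X-X_*,q-q_*)$ converges in $C^3\times C^1$ to a solution of the linearized problem. By \eqref{dF}, with $\delta X=e^{it}\xi$, this problem is
\[
\xi_{tt}+2i\xi_t-\nb(\xi\cdot y)+\tnb\sigma=0,\qquad\dv\xi=0.
\]
Moreover $\xi(0)=0$, $\xi_t(0)=\bar y^{\,m}$, and $|\xi|\le C'm^k$ with $C'$ independent of $m$.

The fields $\zeta=\bar y^{\,m}$ and $\zeta=i\bar y^{\,m}$ are divergence-free and satisfy $\nb(\zeta\cdot y)=(m+1)\zeta$. Test with them and use the symmetry in \eqref{sym}. The moment $A(t)=\int w^\alpha\xi\,y^m\,dy$ then satisfies
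\[
A''+2iA'=(m+1)A,\qquad A(0)=0,\qquad A'(0)=\int w^\alpha|y|^{2m}dy\ge c_0m^{-\alpha-1}.
\]
Thus $|A(T)|=A'(0)\,m^{-1/2}\sinh(\sqrt m\,T)$. For large $m$ this contradicts $|\xi|\le C'm^k$.
\end{proof}

The second example rests on the amplification of gravity waves as they rise through an atmosphere \cite{Hi}.

\begin{proof}[Proof of Theorem \ref{ill}(ii)]
Suppose that $k,T,C$ exist. By linearity we may use complex solutions. Write $y=e^{-s+i\phi}$ and $\xi=\nb^\perp\psi$, and put $\rho=\rho_0(s)$. Then $\rho_s\ge0$, and $\rho=e^{-1/s}$ for small $s$. Testing \eqref{flat} with $\nb^\perp\varphi$ gives
\begin{equation}\label{stream}
\iint\big[\rho(\psi_{tts}\varphi_s+\psi_{tt\phi}\varphi_\phi)+\rho_s\psi_\phi\varphi_\phi\big]\,ds\,d\phi=0.
\end{equation}

For a large integer $m$, put
\[
s_0=m^{-1/2},\qquad z=m(s-s_0),\qquad\tau=\sqrt m\,t,\qquad\hat\rho=\rho/\rho(s_0).
\]
Then $\ell:=\D_z\log\rho=(1+z/\sqrt m)^{-2}$. For $\psi=\hat\rho^{-1/2}u(\tau,z)e^{im\phi}$, equation \eqref{stream} becomes
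\begin{equation}\label{model}
\D_\tau^2\big(-u_{zz}+(1+\tfrac14\ell^2+\tfrac12\ell_z)u\big)+\ell u=0.
\end{equation}

Fix an even nonzero $h\in C_c^\infty(\R)$. When $\ell\equiv1$, the solution $u^0$ with data $(0,h)$ is given by
\[
\widehat{u^0_\tau}(\kappa)=\cos(\tau\nu(\kappa))\,\hat h(\kappa),\qquad\nu(\kappa)=(\kappa^2+\tfrac54)^{-1/2}.
\]
By Plancherel's theorem, $\norm{z^j\D_{\tau,z}^\gamma u^0}_{L^2}\le C_{j,\gamma}(1+\tau)^{j+1}$. For large $\tau$ we also have
\[
\norm{u^0_\tau}_{L^2}\le C,\qquad\norm{zu^0_\tau}_{L^2}\ge c_0\tau,\qquad\norm{z^2u^0_\tau}_{L^2}\le C\tau^2,
\]
where the lower bound uses the Riemann--Lebesgue lemma. By the Cauchy--Schwarz inequality and evenness, there are $c_1,c_2>0$ with
\begin{equation}\label{mass}
\norm{u^0_\tau}_{L^2(z\le-c_1\tau)}\ge c_2\quad\text{for all large }\tau.
\end{equation}

Fix $K>2k/c_1$, and put $\tau_*=K\log m$ and $\Lambda=(\log m)^2$. For large $m$, the time $\tau_*/\sqrt m$ is less than $T$. Let $u=\chi_0(z/\Lambda)u^0$, where $\chi_0\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. The error $R$ that $u$ leaves in \eqref{model} satisfies
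\[
\int_0^{\tau_*}\norm{R}_{L^2}\,d\tau\le C\big(\Lambda m^{-1/2}\tau_*^2+\Lambda^{-3}\tau_*^5\big)\longrightarrow0.
\]

Let $\tilde\psi=\hat\rho^{-1/2}ue^{im\phi}$, and let $\psi$ be the assumed solution with the same initial data. These data have compact support, and the assumed estimate gives $|\psi_{t\phi}|\le Cm^{k+3/2}$. The energy identity for \eqref{stream}, applied to $\psi-\tilde\psi$, gives at $\tau=\tau_*$
\[
\norm{\hat\rho^{1/2}(\psi-\tilde\psi)_{t\phi}}_{L^2(dz\,d\phi)}\le Cm^{3/2}\int_0^{\tau_*}\norm{R}_{L^2}\,d\tau=o(m^{3/2}).
\]

Let $\Sigma=\{-\Lambda\le z\le-c_1\tau_*\}$. We have $|\hat\rho^{1/2}\tilde\psi_{t\phi}|=m^{3/2}|u_\tau|$, and the part of \eqref{mass} with $z<-\Lambda$ tends to zero. On $\Sigma$ we have $\hat\rho\le e^z\le m^{-c_1K}$, because $\ell\ge1$ for $z\le0$. Therefore
\[
\tfrac12c_2m^{3/2}\le\norm{\hat\rho^{1/2}\psi_{t\phi}}_{L^2(\Sigma)}\le C\Lambda^{1/2}m^{k+3/2-c_1K/2}.
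\]
This is false for large $m$.
\end{proof}

\appendix
\section{Preliminaries on Tame Spaces}

We use the terminology of Hamilton \cite{Ha}.

\begin{lemma}\label{app}
\textup{(i)} The spaces $\E$ and $\E_0$ are tame, and $|\nb u|_k\le C_k|u|_{k+2}$. Nonlinear differential operators with smooth coefficients are smooth tame maps on $\E$.

\textup{(ii)} The norms $|\cdot|_k$ satisfy the usual interpolation, product and composition inequalities. In particular,
\[
|u_1|_{d+i}\,|u_2|_{d+j}\le C\big(|u_1|_{d+i+j}\,|u_2|_d+|u_1|_d\,|u_2|_{d+i+j}\big).
\]

\textup{(iii)} There is $d_1=d_1(n,\alpha)$ such that $|u|_k\le C_k\sup_t\norm{u}_{k+d_1,k+d_1}$ for $u\in\E$.

\textup{(iv)} There is a linear operator $\mathcal R$, acting at each fixed time, with $\dv\mathcal Rg=g$ and $|\mathcal Rg|_k\le C_k|g|_k$.
\end{lemma}

\begin{proof}
The set $M=\{(y,r)\in\overline\Omega\times\R:r^2=w(y)\}$ is a closed smooth manifold, with coordinates $(y',r)$ near $r=0$. The fields $Z_1,\dots,Z_p,Y$ span its tangent spaces. By Whitney's theorem that a smooth even function of $r$ is a smooth function of $r^2$ \cite{Wh}, $\E$ is the space of smooth functions on $[0,1]\times M$ that are even in $r$. The norm $|\cdot|_k$ is a $C^k$ norm there. This gives (ii).

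The smooth functions on a compact manifold with boundary form a tame space, and so do those vanishing to infinite order on the boundary \cite[II.1.3]{Ha}. Taking even parts, and for $\E_0$ using a Seeley extension across $t=1$ with a cutoff, exhibits $\E$ and $\E_0$ as tame direct summands of such spaces. For even $u$ we have $\D_wu=\frac12\int_0^1(\D_r^2u)(y',sr)\,ds$, which gives the bound on $\nb u$. The last assertion in (i) follows by composition \cite[II.2.2]{Ha}.

Near $r=0$, the measure $w^\alpha dy$ is comparable to $r^{2\alpha+1}dr\,dy'$. For $\mu>-1$, Hardy's inequality states that
\[
\int_0^{r_0}r^\mu|u|^2dr\le C\int_0^{r_0}r^{\mu+2}\big(|u|^2+|\D_ru|^2\big)dr.
\]
Finitely many applications of it, and Sobolev's inequality, give (iii).

For (iv), write $dy=\gamma\,dy'dw$ near the boundary, and put
\[
\xi_1=\Big(\gamma^{-1}w\int_0^1(\gamma g)(y',sw)\,ds\Big)N.
\]
Then $g-\dv\xi_1$ vanishes in the collar, and both it and $\xi_1$ are bounded by $C|g|_k$ in $|\cdot|_k$. Add to $\xi_1$ the gradient of the Newtonian potential of $g-\dv\xi_1$.
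\end{proof}

\begin{theorem}[Nash--Moser; {\cite[Theorems II.3.1.1 and III.1.1.1]{Ha}}]\label{NM}
Let $\Psi$ be a smooth tame map from an open subset $\mathcal O$ of a tame space into a tame space. Suppose that $\Psi'(U)$ is bijective for every $U\in\mathcal O$. Suppose also that $(U,f)\mapsto\Psi'(U)^{-1}f$ is continuous and, near each point, satisfies
\[
|\Psi'(U)^{-1}f|_k\le C_k\big(1+|U|_{k+d}+|f|_{k+d}\big)
\]
for some $d$ and all $k$. Then $\Psi$ is locally invertible, and its local inverses are smooth tame maps.
\end{theorem}

\end{document}
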